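# Mahler's method and normal numbers: the theory of strongly irreducible systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mahler's method shows that every exact relation between values of Mahler functions comes from a relation between the functions. We prove that, for a large class of systems, the same is true of every statistical bias in their digits. Consider a Mahler system given by integer matrices that act strongly irreducibly, and an integer $b\ge2$ prime to their determinants. Our first main result states that a linear combination of the values at $1/b$ is normal in base $b$, unless a functional relation forces it to be rational. Our second main result states that irrational values attached to inequivalent systems have statistically independent digits. For instance, $\prod_{k\ge0}(1+b^{-2^k}+b^{-2^{k+1}})$ is normal in base $b$ for every $b\ge2$. The proofs combine the Subspace Theorem, products of random matrices and entropy.

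## 1. Introduction

A real number $\xi$ is *normal* in base $b$ if the sequence $(b^n\xi)$ is equidistributed modulo $1$. Equivalently, each block of $k$ digits occurs in its expansion with frequency $b^{-k}$. Numbers $\xi_1,\dots,\xi_m$ are *jointly normal* if $(b^n\xi_1,\dots,b^n\xi_m)$ is equidistributed in $\mathbb R^m/\mathbb Z^m$. By Weyl's criterion, this holds exactly when all their non-trivial integer combinations are normal. An infinite family is jointly normal if its finite subfamilies are.

Since Borel, one expects a constant arising in analysis to be normal unless there is a visible obstruction, but this is very rarely known. For the weaker property of linear independence over $\mathbb Q$, Mahler's method does show that the only obstructions are relations between functions. This paper establishes the same principle for normality.

### 1.1. Integral Mahler systems

Let $q\ge2$, and let $A_0,\dots,A_{q-1}$ be $d\times d$ integer matrices. We study column vectors $F(z)=\sum_{n\ge0}v(n)z^n$, with $v(n)\in\mathbb Z^d$, that satisfy
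$$F(z)=A(z)F(z^q),\qquad A(z)=A_0+A_1z+\dots+A_{q-1}z^{q-1}. \tag{1.1}$$
This means that $v(qn+i)=A_iv(n)$ for all $n\ge0$ and $0\le i<q$. The sequences $\ell v(n)$ obtained in this way, with $\ell$ an integer row vector, are exactly the integer-valued $q$-regular sequences of Allouche and Shallit [AS]. They grow at most polynomially, so $F$ converges in the open unit disc.

**Definition 1.1.** The system, or the tuple $(A_i)$, is *strongly irreducible* if $d\ge2$, the $A_i$ are non-singular, and no finite non-empty union of proper non-zero subspaces of $\mathbb C^d$ is stable under all the $A_i$.

For $d\ge 2$, this holds for instance when the Zariski closure of the group generated by the $A_i$ contains $\mathrm{SL}_d$.

**Definition 1.2.** An integer $b\ge2$ is *admissible* if it is prime to $\det A_0\cdots\det A_{q-1}$.

### 1.2. Previous results

**1.2.1. Exact relations.** Nishioka [Ni] determined the transcendence degree of the values of a one-variable system at a regular algebraic point. Philippon [Ph] and Adamczewski and Faverjon [AF1] showed that the relations themselves lift. In [AF2], which is our starting point, Adamczewski and Faverjon proved a lifting theorem and a purity theorem for regular singular systems in several variables. They later removed the regular singular hypothesis [AF3], and decomposed the algebra of all Mahler values into linearly disjoint pieces [AF4]. These results do not address frequencies of digits.

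**1.2.2. Digits.** Automatic numbers are Mahler values and are never normal. In the other direction, the Korobov–Stoneham numbers $\sum_k c^{-k}b^{-c^k}$, with $b,c\ge2$ coprime, are Mahler values that are normal in base $b$ (see [BC]). The proof depends on the gaps and the denominators of these particular series. We know of no published normality theorem for a general class of Mahler systems.

## 2. Main results

**Theorem 2.1 (Lifting).** *Let $F$ satisfy a strongly irreducible system (1.1), let $b$ be admissible, and let $\ell\in\mathbb Z^d$ be a row vector. The following are equivalent.*

1. *The number $\ell F(1/b)$ is not normal in base $b$.*
2. *The number $\ell F(1/b)$ is rational.*
3. *There is a row $R(z)\in\mathbb Q(z)^d$, with no pole at $1/b$, such that $R(1/b)=\ell$ and $R(z)F(z)$ is a rational constant.*

The following immediate consequence replaces the linear independence given by [AF2, Corollary 2.2] with independence of the digits.

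**Corollary 2.2.** *In Theorem 2.1, let $f_1,\dots,f_d$ be the coordinates of $F$. If $1,f_1,\dots,f_d$ are linearly independent over $\mathbb Q(z)$, then $f_1(1/b),\dots,f_d(1/b)$ are jointly normal in base $b$.*

We call two tuples $(A_i)$ and $(A_i')$ *equivalent* if $A_i'=c_iPA_iP^{-1}$ for all $i$, for some invertible complex matrix $P$ and some $c_i\in\mathbb C^\star$.

**Theorem 2.3 (Purity).** *Let $F_1,\dots,F_m$ satisfy pairwise inequivalent strongly irreducible systems (1.1) with the same $q$, and let $b$ be admissible for all of them. Let $\ell_j$ be integer rows such that each $\xi_j=\ell_jF_j(1/b)$ is irrational. Then $\xi_1,\dots,\xi_m$ are jointly normal in base $b$.*

**Theorem 2.4 (Derivatives).** *In Theorem 2.1, set $f=\ell F$. If $b$ is prime to $q$ and $f(1/b)$ is irrational, then $f(1/b),f'(1/b),f''(1/b),\dots$ are jointly normal in base $b$.*

The hypotheses are easy to check on classical examples.

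**Corollary 2.5.** *Fix $b\ge2$. Let $(\alpha,\beta)$ range over all pairs of integers prime to $b$ with $\alpha\ne\beta+1$ and $(\alpha,\beta)\ne(-1,1)$. Then the numbers*
$$\prod_{k\ge0}\Big(1+\alpha\,b^{-2^k}+\beta\,b^{-2^{k+1}}\Big)$$
*are jointly normal in base $b$.*

The pair $(1,1)$ is allowed for every $b$. It corresponds to the generating series of Stern's diatomic sequence.

**Remark 2.6.** Irreducibility alone would not suffice in Theorem 2.1. Take $q=2$, $A_0=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, $A_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $v(0)=\binom10$. The absolute values of the coefficients of $f_2$ form the Thue–Morse sequence. For $b\ge4$, the number $f_2(1/b)+b/(b-1)$ is thus irrational and has only the digits $0,1,2$.

We do not know whether the admissibility of $b$ is needed. The method does not reach scalar products such as $\prod_k(1+3\cdot2^{-2^k})$. It gives no rate of convergence, and says nothing about bases multiplicatively independent of $b$.

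The paper is organized as follows. Section 3 states an axiomatic theorem and expresses the digits through a random walk on a torus. Section 4 shows that the starting points of this walk are far from certain rational points. It uses the Subspace Theorem in the spirit of Corvaja and Zannier [CZ] and of Adamczewski and Bugeaud [AB]. Section 5 deduces that the limit measures have positive dimension, by a drift argument modelled on Eskin and Margulis [EM]. Sections 6 and 7 pass from positive dimension to equidistribution by adapting an argument of Host [Ho]. The results above are derived in Section 8.

Walks by *automorphisms* of a torus were treated by Bourgain, Furman, Lindenstrauss and Mozes [BFLM] and by Benoist and Quint [BQ1]. Their work suggested our approach. We do not use their equidistribution theorems, since our matrices need not be unimodular.

*Notation.* We write $\mathbf e(x)=e^{2\pi ix}$. Points of $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ are rows, on which matrices act from the right. The maximum norms on $\mathbb R^d$ and $\mathbb Q_p^d$ are $\|\cdot\|$ and $\|\cdot\|_p$, and $\|y\|_{\mathbb T}$ is the distance from $y$ to $\mathbb Z^d$. The least common denominator of $w\in\mathbb Q^d$ is $\operatorname{den}w$.

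From now on $b$ is admissible, and $\Gamma\subset\mathrm{GL}_d(\mathbb Q)$ is the group generated by the $A_i$. Let $S$ be the set of primes dividing $\prod\det A_i$, and let $D=\max|\det A_i|$. An *$S$-number* is a positive integer whose prime factors all lie in $S$. It is therefore prime to $b$. Finally, $g_L$ denotes the product of $L$ independent random matrices $A_i$, with $i$ uniform in $\{0,\dots,q-1\}$.

## 3. An axiomatic theorem

### 3.1. Tails

For $r=\sum_{i<k}r_iq^i$ with digits $0\le r_i<q$, set $M_k(r)=A_{r_0}\cdots A_{r_{k-1}}$. Then $v(r+q^km)=M_k(r)v(m)$. When $r$ is uniform in $[0,q^k)$, the matrix $M_k(r)$ has the law of $g_k$. Define the real rows
$$\theta_k(r)=\sum_{r\le n<q^k}b^{r-n}\,\ell M_k(n),\qquad 0\le r\le q^k .$$
Directly from the definition, we have
$$\theta_k(r+n)\equiv b^n\theta_k(r)\pmod{\mathbb Z^d}\qquad(0\le n\le q^k-r), \tag{3.1}$$
$$\theta_{k+L}(r+q^km)=\theta_k(r)M_L(m)+b^{r-q^k}\theta_{k+L}\big(q^k(m+1)\big) \tag{3.2}$$
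for $r<q^k$ and $m<q^L$, and
$$\|\theta_k(r)\|\le C_0^{k+1} \tag{3.3}$$
for a constant $C_0$. Let $\sigma_k$ be the law on $\mathbb T^d$ of $\theta_k(r)$, for $r$ uniform in $[0,q^k)$.

We say that $\ell$ *telescopes* if there are $j\ge0$ and rows $u,u'\in\mathbb Q^d$ such that $\theta_j(0)=u-b^{-q^j}u'$ and
$$u'A_{q-1}^cA_i=uA_0^cA_{i+1}\qquad(c\ge0,\ 0\le i\le q-2). \tag{3.4}$$

**Lemma 3.1.** *If $\ell$ telescopes, then assertion (3) of Theorem 2.1 holds. In particular $\ell F(1/b)$ is rational.*

*Proof.* Every $m\ge0$ has, as its lowest digits, some number $c\ge0$ of digits $q-1$ followed by a digit $i\le q-2$. Hence (3.4) gives $u'v(m)=uv(m+1)$ for all $m$, that is, $(u-zu')F(z)=uv(0)$.

We also have $F(z)=A^{(j)}(z)F(z^{q^j})$, where $A^{(j)}(z)=\sum_{r<q^j}M_j(r)z^r$. The integer matrix $b^{q^j-1}A^{(j)}(1/b)$ is congruent to $A_{q-1}^j$ modulo $b$, so it is non-singular. Since $\theta_j(0)=\ell A^{(j)}(1/b)$, we may take $R(z)=(u-z^{q^j}u')A^{(j)}(z)^{-1}$. ∎

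### 3.2. Statement

**Theorem 3.2.** *Let $F$ satisfy (1.1), let $b$ be admissible, and let $\ell\in\mathbb Z^d$. Assume the following.*

- **(A)** *For every finite-index subgroup $\Delta'$ of $[\Gamma,\Gamma]$, the orbit $\Delta'v(0)$ lies in no affine hyperplane.*
- **(B)** *There is a $\Gamma$-stable subspace $W$ of the column space $\mathbb Q^d$ such that $(A_i|_W)$ is strongly irreducible.*
- **(C)** *The form $\ell|_W$ does not telescope with respect to $(A_i|_W)$.*

*Then $\ell F(1/b)$ is normal in base $b$.*

## 4. A Diophantine estimate

We first treat rational approximations with small denominators. Set $N_0=q^{2d}+4$ and $\kappa=2qN_0$.

**Lemma 4.1.** *Let $\varepsilon>0$. Suppose that for infinitely many $k$ there are integers $r\ge0$, $Q\ge1$ and a real $\tau\ge\varepsilon q^k$ with*
$$r+\tau\le q^k,\qquad Q\le b^{\tau/\kappa},\qquad\|Q\theta_k(r)\|_{\mathbb T}\le b^{-\tau}.$$
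*Then $\ell$ telescopes.*

*Proof.* Choose $j$ with $N_0q^j\le\tau<N_0q^{j+1}$, and put $z=b^{-q^j}$ and $M=M_{k-j}$. Then $k-j$ is bounded, $k-j\ge2d$, and $Q\le z^{-1/2}$.

Let $m_0=\lceil r/q^j\rceil$. For $m_0\le m\le m_0+N_0-3$, formulas (3.1) and (3.3) give
$$Q\theta_k(q^jm)=p_m+\eta_m,\qquad p_m\in\mathbb Z^d,\quad\|\eta_m\|\le z^2,\quad\|p_m\|\le z^{-1/2-o(1)}.$$
By (3.2), for $m_0\le m\le m_0+N_0-4$,
$$Q\theta_j(0)M(m)-p_m+zp_{m+1}=\eta_m-z\eta_{m+1}.$$
The left side lies in $z\mathbb Z^d$, and the right side has norm less than $z$ for large $k$. So both vanish, and
$$Q\theta_j(0)=p_mM(m)^{-1}-z\,p_{m+1}M(m)^{-1}.$$
The first term on the right has bounded denominator, and the second tends to $0$. For large $k$, the first term is therefore independent of $m$, and then so is the second. Write $p_mM(m)^{-1}=Qu$ and $p_{m+1}M(m)^{-1}=Qu'$.

We obtain $\theta_j(0)=u-zu'$, and $u'M(m)=uM(m+1)$ for $N_0-4=q^{2d}$ consecutive values of $m$. These cover all residues modulo $q^{2d}$. Cancelling the matrices attached to the common high digits of $m$ and $m+1$ yields (3.4) for $c<2d$. By the Cayley–Hamilton theorem, the difference of the two sides of (3.4) satisfies a linear recurrence of order $2d$ in $c$. It thus vanishes for all $c$. ∎

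For larger denominators we use the Subspace Theorem [BG, §7.2] in the following form. *Let $\Sigma$ be a finite set of places of $\mathbb Q$ containing $\infty$. For $p\in\Sigma$, let $\Lambda_{p,1},\dots,\Lambda_{p,m}$ be independent rational linear forms in $m$ variables, and let $\eta>0$. Then the non-zero vectors $x\in\mathbb Q^m$ that are integral outside $\Sigma$ and satisfy*
$$\prod_{p\in\Sigma}\prod_i|\Lambda_{p,i}(x)|_p\le H(x)^{-\eta}$$
*lie in finitely many proper subspaces.* Here $H$ is the projective height.

**Proposition 4.2.** *Assume that $\ell$ does not telescope. Fix an integer $a\ge1$ and reals $C>0$, $0<\varepsilon<1$. For all large $k$, all $0\le r\le(1-\varepsilon)q^k$ and all $S$-numbers $Q\le b^{Cq^k}$, we have*
$$\|aQ\,\theta_k(r)\|_{\mathbb T}>b^{-\varepsilon q^k}.$$

*Proof.* Suppose that this fails for infinitely many $k$. We pass freely to subsequences. Fix $n=\lceil(8d+2)/\varepsilon\rceil$, and then a power $N=q^{j_0}$ with $N\ge2\kappa(dn+1)/\varepsilon$. Put $j=k-j_0$, $z=b^{-q^j}$ and $m=\lceil r/q^j\rceil$. We may assume that $m$ is constant. Setting $\Theta=\theta_j(0)\in z\mathbb Z^d$, we have
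$$t:=\theta_k(q^jm)=\Theta\sum_{m\le i<N}M_{j_0}(i)z^{i-m}.$$
By (3.1), there is $y\in Q^{-1}\mathbb Z^d$ with
$$\|y-at\|\le Q^{-1}z^{\varepsilon N/2}. \tag{4.1}$$

*We claim that, along a subsequence, each coordinate of $y$ has denominator $O(z^{-n})$.* It is enough to treat $y_1$.

Regard the numbers $\Theta_\mu z^i$, for $1\le\mu\le d$ and $0\le i<N+n$, as sequences indexed by $k$. Pass to a subsequence on which their $\mathbb Q$-span has the least possible dimension, and choose a basis $X_1,\dots,X_e$ among them. By minimality, no non-zero rational form in $X$ vanishes for infinitely many $k$.

For $0\le i<n$, put $Y_i=y_1z^i$. We have $at_1z^i=\Lambda_i(X)$ for fixed rational forms $\Lambda_i$. Let $\Sigma$ consist of $\infty$, $S$ and the primes dividing $b$. We apply the Subspace Theorem to the vectors $(Y,X)$. We use the coordinate forms at every place, except that $Y_i-\Lambda_i(X)$ replaces $Y_i$ at infinity.

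We have $\prod_{p\in\Sigma}|z|_p=1$, and the product of the $|y_1|_p$ over the finite places of $\Sigma$ is at most $Q$. So by (4.1), each $Y_i$ contributes at most $z^{\varepsilon N/2}$ to the double product. Each $X_\mu$ contributes at most $\|\Theta\|z^{-1}\le z^{-2}$. The double product is thus at most
$$z^{n\varepsilon N/2-2d(N+n)}\le z^N,$$
while the height of $(Y,X)$ is at most $z^{-O(1)}$.

Along a subsequence we therefore get a fixed non-trivial relation $P(z)y_1=\Lambda(X)$ with integer coefficients, where $\deg P<n$. The choice of $X$ forces $P\ne0$. For large $k$, the number $z^{-n}P(z)$ is a non-zero integer of size $O(z^{-n})$, and its product with $y_1$ lies in $\mathbb Z[1/b]$. The denominator of $y_1$ divides $Q$, so it is prime to $b$. Hence it divides $z^{-n}P(z)$, which proves the claim.

Now $Q'=\operatorname{den}y$ divides $Q$ and is $O(z^{-dn})$. Set $\tau=\varepsilon q^k/2$, so that $b^{-\tau}=z^{\varepsilon N/2}$. By (4.1) and the choice of $N$, for large $k$,
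$$q^jm+\tau\le q^k,\qquad aQ'\le z^{-dn-1}\le b^{\tau/\kappa},\qquad\|aQ't\|_{\mathbb T}\le b^{-\tau}.$$
By Lemma 4.1, $\ell$ telescopes. This is a contradiction. ∎

## 5. A non-concentration theorem

In this section $(A_i)$ is strongly irreducible. Our aim is the following result.

**Theorem 5.1.** *Assume that $\ell$ does not telescope. There are $C,s>0$ such that every weak limit point $\nu$ of $(\sigma_k)$ gives mass at most $C\rho^s$ to every ball of radius $\rho$.*

### 5.1. Expansion

We use the following facts, which go back to Furstenberg; see [BQ2, Theorems 4.28 and 4.31]. *Let $\mathbb K$ be $\mathbb R$ or $\mathbb Q_p$, and suppose that $\Gamma$ acts strongly irreducibly on the row space $\mathbb K^d$. Then $L^{-1}\mathbb E\log(\|ug_L\|/\|u\|)$ converges, uniformly in $u\ne0$, to a constant*
$$\lambda\ge d^{-1}\,\mathbb E\log|\det g_1|.$$
*The inequality is strict if $\Gamma$ is unbounded in $\mathrm{PGL}_d(\mathbb K)$.*

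By Burnside's theorem, every finite-index subgroup of $\Gamma$ spans the full matrix algebra. So these facts apply at every place and define exponents $\lambda_\infty$ and $\lambda_p$.

The adjoint image of $\Gamma$ is infinite, since otherwise a finite-index subgroup would be scalar. Its entries are integral outside $S$, so it is unbounded at some place of $S\cup\{\infty\}$. The product formula then gives $\lambda_\infty+\sum_{p\in S}\lambda_p>0$. Fix $\delta>0$ such that
$$\lambda_\infty+(1+\delta)\sum_{p\in S}\lambda_p>0. \tag{5.1}$$

Let $\mathbb Z_S$ be the ring of rationals whose denominator is an $S$-number. For $\eta\in\mathbb R^d\setminus\{0\}$ and $w\in\mathbb Z_S^d$, set
$$\Phi(\eta,w)=\|\eta\|\,(\operatorname{den}w)^{1+\delta}.$$

**Lemma 5.2.** *There are $C,c,s>0$ such that, for all $\eta$, $w$ and $L$,*
$$\mathbb E\,\Phi(\eta g_L,wg_L)^{-s}\le Ce^{-cL}\,\Phi(\eta,w)^{-s}.$$

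*Proof.* We have $\operatorname{den}w=\prod_{p\in S}\max(1,\|w\|_p)$ and $\|wg_L\|_p\le\|w\|_p$. Hence, for $w\ne0$,
$$\frac{\operatorname{den}(wg_L)}{\operatorname{den}w}\ge\prod_{p\in S}\frac{\|wg_L\|_p}{\|w\|_p}.$$
For $w=0$ the left side equals $1$, and we may use any non-zero vector on the right.

By (5.1), there is thus an $L_0$ such that $Z=\log\Phi(\eta g_{L_0},wg_{L_0})-\log\Phi(\eta,w)$ has $\mathbb EZ\ge1$ for all $\eta$ and $w$. Moreover $|Z|\le B$ for a constant $B\ge1$. For $s=1/(2B^2)$ we get
$$\mathbb Ee^{-sZ}\le1-s+s^2B^2=1-s/2 .$$
It remains to iterate this inequality. ∎

Put $\varepsilon_0=c/s$. We say that $y\in\mathbb R^d$ is *$L$-good* if $\|Qy\|_{\mathbb T}\ge e^{-\varepsilon_0L}$ for all $S$-numbers $Q\le D^L$.

**Lemma 5.3.** *There is a constant $C_1$ such that $\mathbb P(\|yg_L\|_{\mathbb T}\le\rho)\le C_1\rho^s$ for all $L$, all $L$-good $y$ and all $0<\rho<1/2$.*

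*Proof.* Let $g_j$ be the product of the first $j$ factors of $g_L$, and let $y_j=yg_j$. Call $w\in\mathbb Z_S^d$ *close* to $y_j$ if $\|y_j-w\|\operatorname{den}w<1/2$. At most one vector with a given denominator is close to $y_j$.

Suppose that $\|y_L-w_L\|\le\rho$ with $w_L\in\mathbb Z^d$. Put $w_j=w_Lg_L^{-1}g_j\in\mathbb Z_S^d$. Let $j$ be the least index such that $w_j$ is close to $y_j$, and let $Q=\operatorname{den}w_j$.

If $j\ge1$, then $w_{j-1}$ is not close to $y_{j-1}$. One step changes norms and denominators by bounded factors, so $\Phi(y_j-w_j,w_j)\gg Q^\delta$. If $j=0$, then $Q\le D^L$, so $\Phi(y_0-w_0,w_0)\ge e^{-\varepsilon_0L}Q^\delta$.

Now fix $j$ and $Q$. The first $j$ factors determine the only possible $w_j$. The remaining factors are independent of them, and must bring $\Phi$ down to at most $\rho$. By Lemma 5.2 and Markov's inequality, this has probability $\ll\rho^se^{-c(L-j)}Q^{-\delta s}$ if $j\ge1$, and $\ll\rho^sQ^{-\delta s}$ if $j=0$. We conclude by summing over $j$ and $Q$, since $\sum Q^{-\delta s}$ converges over the $S$-numbers. ∎

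### 5.2. Proof of Theorem 5.1

Fix $\omega>1$. For large $K$, define $k$ by $q^{k-1}<\omega K\le q^k$, and put $L=K-k$. Thus $L\sim K$, and $q^k$ has the order of magnitude of $L$.

*We first show that $\theta_k(r)-\theta_k(r')$ is $L$-good for all but $o(q^{2k})$ pairs $(r,r')$.* Round the exponents of each $S$-number $Q\le D^L$ up to multiples of $\lceil\varepsilon_1L\rceil$, where $\varepsilon_1>0$ is a small constant. This produces a set $\mathcal Q$ of $S$-numbers of size $e^{O(L)}$, with $\#\mathcal Q$ bounded, such that every bad pair satisfies
$$\|Q(\theta_k(r)-\theta_k(r'))\|_{\mathbb T}\le e^{-\varepsilon_0L/2} \tag{5.2}$$
for some $Q\in\mathcal Q$.

Fix a small $\varepsilon>0$ and an integer $n_0$. If (5.2) holds for both $r$ and $r+n$, with the same $Q$ and $r'$ and with $1\le n\le n_0$, then (3.1) gives
$$\|(b^n-1)Q\,\theta_k(r)\|_{\mathbb T}\le2e^{-\varepsilon_0L/2}.$$
For large $K$ and $r\le(1-\varepsilon)q^k$, Proposition 4.2 excludes this. The proportion of bad pairs is therefore at most $\varepsilon+\#\mathcal Q/n_0+o(1)$, which proves the assertion.

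Let $B$ be an open ball of radius $\rho<1/8$, and let $2B$ be the concentric ball of radius $2\rho$. Take $r$, $r'$ and $g_L$ independent, with $r,r'$ uniform in $[0,q^k)$. By the Cauchy–Schwarz inequality and Lemma 5.3,
$$\mathbb P\big(\theta_k(r)g_L\in2B\big)^2\le\mathbb P\big(\|(\theta_k(r)-\theta_k(r'))g_L\|_{\mathbb T}\le4\rho\big)\le C_1(4\rho)^s+o(1).$$
By (3.3), the last term of (3.2) is $o(1)$ whenever $q^k-r\ge C_2K$, for a constant $C_2$ independent of $\omega$. Hence
$$\nu(B)\le\limsup_K\sigma_K(B)\le C_2/\omega+\big(C_1(4\rho)^s\big)^{1/2}.$$
Letting $\omega\to\infty$ ends the proof. ∎

## 6. Fourier decay

**Proposition 6.1.** *Assume (A), and let $v\in\mathbb Z^d$ be a non-zero multiple of a vector in $\Gamma v(0)$. For every $\varepsilon>0$ there is an integer $J$ such that*
$$\limsup_{L\to\infty}\,|\mathbb E\,\mathbf e(wg_Lv)|\le\varepsilon$$
*for every row $w\in\mathbb Z[1/b]^d/\mathbb Z^d$ with $b^Jw\ne0$.*

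*Proof.* Put $\Delta=[\Gamma,\Gamma]$. Since $\Delta$ is normal in $\Gamma$, condition (A) also holds with $v$ in place of $v(0)$. Let $H$ be the closure of $\Delta$ in $\prod_{p\mid b}\mathrm{GL}_d(\mathbb Z_p)$, with Haar probability measure $dh$.

A random walk on a finite group generated by its steps becomes asymptotically uniform on cosets of a normal subgroup with cyclic quotient [KI]. So, modulo any fixed power of $b$, the law of $g_L$ is asymptotically invariant under right multiplication by $\Delta$. Since $wg_L$ has the same order as $w$, it suffices to prove that
$$I(w)=\int_H\mathbf e(whv)\,dh$$
tends to $0$ as the order of $w$ tends to infinity.

Suppose instead that $|I(w)|\ge\varepsilon$ along a sequence of unbounded order. We may assume that, for a fixed $p\mid b$, the $p$-primary part of $w$ is $p^{-n}w_0$ with $n\to\infty$, and that $w_0$ tends to a row $w_*\in\mathbb Z_p^d$ of norm $1$.

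Let $\Delta_1$ be the finite-index subgroup of those $\gamma\in\Delta$ that are congruent to $1$ modulo $b^2$. For $\gamma\in\Delta_1$, let $X_\gamma$ be the $p$-adic logarithm of $\gamma$. As a limit of powers of $\gamma$, the group $H$ contains the element that is trivial away from $p$ and has $p$-component
$$\gamma^{p^{\lceil n/2\rceil}}\equiv1+p^{\lceil n/2\rceil}X_\gamma\pmod{p^n}.$$
On the closed subgroup generated by these elements, $x\mapsto\mathbf e(w(x-1)hv)$ is a character for each $h\in H$. Averaging over this subgroup, and writing $h_p$ for the $p$-component of $h$, we find
$$|I(w)|\le\operatorname{meas}\{h:\ w_0X_\gamma h_pv\equiv0\ (\mathrm{mod}\ p^{\lfloor n/2\rfloor})\text{ for all }\gamma\in\Delta_1\}.$$

Let $G$ be the Zariski closure of $\Delta$ over $\overline{\mathbb Q}_p$, equipped with the image of $dh$ under $h\mapsto h_p$. Passing to the limit, we see that the algebraic set
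$$Z=\{x\in G:\ w_*X_\gamma xv=0\text{ for all }\gamma\in\Delta_1\}$$
has measure at least $\varepsilon$.

Choose an irreducible closed subset $Y\subset Z$ of positive measure and of the least possible dimension. Its distinct left translates by $\Delta$ have equal measure and meet in null sets, so there are finitely many of them. Hence $Y$ is stable under a finite-index subgroup of $\Delta$, and so under the identity component $G^0$. It follows that $Z$ contains a coset $x_0G^0$.

By (A), the set $G^0v$ spans the whole space. Therefore $w_*X_\gamma=0$, and so $w_*\gamma=w_*$, for all $\gamma\in\Delta_1$. The set $\Delta_1v$ of rational vectors then lies in an affine hyperplane. This contradicts (A). ∎

## 7. Proof of Theorem 3.2

### 7.1. Limit measures

Let $T$ denote multiplication by $b$ on $\mathbb T^d$. Let $\nu_0$ be a weak limit of $\sigma_K$ along a subsequence. By diagonal extraction, we may assume that $\sigma_{K-L}$ converges to a measure $\nu_L$ for every $L\ge0$. Formula (3.1) shows that each $\nu_L$ is $T$-invariant. By (3.2) and (3.3),
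$$\text{if } y \text{ has law } \nu_L \text{ and is independent of } g_L, \text{ then } yg_L \text{ has law } \nu_0. \tag{7.1}$$

Extend a basis of $W\cap\mathbb Z^d$ to a basis of $\mathbb Z^d$. In this basis, the first $\dim W$ coordinates of $\theta_k(r)$ form the tail attached to $\ell|_W$ and $(A_i|_W)$, for which $b$ is still admissible. By (B), (C) and Theorem 5.1,
$$\nu_0(B)\le C\rho^s\quad\text{for every ball } B \text{ of radius } \rho. \tag{7.2}$$

### 7.2. Collision probabilities

Let $y$ have a $T$-invariant law $\nu$, and let $y'$ be a conditionally independent copy of $y$ given $T^My$. Put
$$c_M(\nu)=\mathbb P(y=y').$$
We use three standard facts about the entropy $\operatorname{ent}(\nu)$ of $T$. It is affine in $\nu$, it is preserved by finite-to-one factor maps, and the conditional entropy of $y$ given $T^My$ equals $M\operatorname{ent}(\nu)$.

**Lemma 7.1.** *We have $c_M(\nu_0)\to0$ as $M\to\infty$.*

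*Proof.* Let $\phi(y)$ be the conditional mass of $y$ given $Ty$. Then
$$c_M(\nu_0)=\int\prod_{j<M}\phi(T^jy)\,d\nu_0(y).$$
By Poincaré recurrence, the product tends to $0$ almost everywhere outside the set $E=\{y:\phi(T^jy)=1\text{ for all }j\ge0\}$. This set is invariant up to a null set.

Suppose that $\nu_0(E)>0$. The map $T$ is injective on $E$ up to a null set, so the normalized restriction of $\nu_0$ to $E$ has entropy zero. But (7.2), applied to cubes of side $b^{-M}$, shows that this entropy is at least $s\log b$. Hence $\nu_0(E)=0$. ∎

The next lemma provides the uniformity in $L$ that we need.

**Lemma 7.2.** *We have $c_M(\nu_L)=c_M(\nu_0)$ for all $L$ and $M$.*

*Proof.* Let $x=yg_L$ as in (7.1). Each value of $g_L$ defines a finite-to-one map commuting with $T$, so $\operatorname{ent}(\nu_0)=\operatorname{ent}(\nu_L)$.

Since $\det g_L$ is prime to $b$, the matrix $g_L$ maps each fibre of $T^M$ bijectively onto a fibre of $T^M$. The conditional law of $x$ given $(g_L,T^My)$ therefore has mean entropy $M\operatorname{ent}(\nu_L)$ and mean collision probability $c_M(\nu_L)$.

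The variable $T^Mx$ is a function of $(g_L,T^My)$, and the conditional entropy of $x$ given $T^Mx$ is $M\operatorname{ent}(\nu_0)$. The two conditional entropies are thus equal. By strict concavity of entropy, the two conditional laws of $x$ agree almost surely. ∎

### 7.3. End of the proof

Let $v=a\,v(m)$, where $a\ne0$ and $m\ge0$ are integers. Fix $\varepsilon>0$, take $J$ from Proposition 6.1, and let $M>J$. Let $(y,y')$ be as in §7.2 for $\nu=\nu_L$, independent of $g_L$, and put $w=y-y'$. Conditioning on $(g_L,T^My)$ and applying the Cauchy–Schwarz inequality, we get
$$\Big|\int\mathbf e(xv)\,d\nu_0(x)\Big|^2=|\mathbb E\,\mathbf e(yg_Lv)|^2\le\mathbb E\,\mathbf e(wg_Lv).$$
We have $b^Mw=0$. By invariance and Lemma 7.2,
$$\mathbb P(b^Jw=0)=c_{M-J}(\nu_L)=c_{M-J}(\nu_0).$$
Since $w$ is independent of $g_L$, it follows that
$$\Big|\int\mathbf e(xv)\,d\nu_0(x)\Big|^2\le c_{M-J}(\nu_0)+\max_{b^Mw=0,\ b^Jw\ne0}|\mathbb E\,\mathbf e(wg_Lv)|.$$
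The maximum is over a finite set. Letting $L\to\infty$, then $M\to\infty$, and then $\varepsilon\to0$ shows that the integral vanishes. As $\nu_0$ was an arbitrary limit point,
$$\int\mathbf e(a\,xv(m))\,d\sigma_k(x)\longrightarrow0\qquad(k\to\infty). \tag{7.3}$$

Put $\xi=\ell F(1/b)$. For fixed $m$ and $0\le r<q^k$, the polynomial growth of $v(n)$ gives
$$b^{q^km+r}\xi\equiv\theta_k(r)v(m)+O_m\big(b^{r-q^k}e^{O(k)}\big)\pmod1.$$
The error tends to $0$ except for $O(k)$ values of $r$. By (7.3), the sum of $\mathbf e(ab^n\xi)$ over the block $q^km\le n<q^k(m+1)$ is thus $o(q^k)$.

Fix $L$. For large $N$, choose $k$ with $q^{k+L}\le N<q^{k+L+1}$. Then $[0,N)$ is a union of such blocks with $m<q^{L+1}$, together with at most $q^{-L}N$ further integers. Therefore
$$\limsup_{N\to\infty}\Big|\frac1N\sum_{n<N}\mathbf e(ab^n\xi)\Big|\le q^{-L}.$$
Since $L$ and $a\ne0$ are arbitrary, $\xi$ is normal by Weyl's criterion. ∎

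## 8. Proofs of the main results

We begin with a remark on algebraic groups. Suppose that $\mathbb C^d=V_1\oplus\dots\oplus V_m$, where each $V_j$ is $\Gamma$-stable and carries a strongly irreducible tuple. Let $G$ be the Zariski closure of $\Gamma$. Then $G^0$ acts irreducibly on each $V_j$, so it is reductive and its centre acts on each $V_j$ by scalars.

Hence $G'=[G^0,G^0]$ is connected, semisimple and perfect, and it acts irreducibly on each $V_j$. It is contained in the Zariski closure of every finite-index subgroup of the first or second derived group of $\Gamma$. Moreover, in any direct sum of copies of the $V_j$, *every $G'$-stable affine subspace is linear*. Indeed, it defines a fixed vector in a quotient module, and such quotients have no non-zero fixed vector.

### 8.1. Proof of Theorems 2.1 and 2.3

Consider the direct sum of $m$ pairwise inequivalent strongly irreducible systems with non-zero solutions. Then $v(0)$ has a non-zero component in each $V_j$. We check (A).

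The $G'$-modules $V_j$ are pairwise non-isomorphic. Otherwise, by Schur's lemma, some $\operatorname{Hom}_{G'}(V_i,V_j)$ with $i\ne j$ would be a line. This line would be stable under $G$, because $G'$ is normal in $G$. A generator $P$ of the line would then make the two systems equivalent.

The affine span of $\Delta'v(0)$ is $G'$-stable. It is thus a submodule, hence a sum of some of the $V_j$. As it contains $v(0)$, it is the whole space, and (A) holds.

In Theorem 2.1, the implications (3) ⇒ (2) ⇒ (1) are clear, and so is the case $F=0$. If $F\ne0$ and (1) holds, then Theorem 3.2 with $W=\mathbb Q^d$ shows that $\ell$ telescopes. Lemma 3.1 gives (3).

In Theorem 2.3, let $a_1,\dots,a_m$ be integers with some $a_j\ne0$. Apply Theorem 3.2 to the direct sum, with $\ell=(a_1\ell_1,\dots,a_m\ell_m)$ and with $W$ the $j$-th summand. Since $a_j\xi_j$ is irrational, Lemma 3.1 gives (C). Hence $\sum_ia_i\xi_i$ is normal. ∎

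### 8.2. Proof of Theorem 2.4

A non-trivial integer combination of the numbers $f^{(i)}(1/b)$ has the form $\sum_nP(n)\,\ell v(n)\,b^{-n}$, where $P\in\mathbb Z[X]$ is non-zero. Let $t=\deg P$.

Let $\pi(x)$ be the column with entries $1,x,\dots,x^t$, and define integer matrices $B_i$ by $B_i\pi(x)=\pi(qx+i)$. They are lower triangular, with diagonal $1,q,\dots,q^t$. The vectors $\pi(n)\otimes v(n)$ satisfy the system with matrices $B_i\otimes A_i$, for which $b$ is admissible. Let $\widetilde\Gamma$ be its group, and let $\Delta'$ have finite index in $[\widetilde\Gamma,\widetilde\Gamma]$.

The affine group of the line is metabelian, so the second derived group of $\widetilde\Gamma$ acts trivially on the first tensor factor. The Zariski closure of $\Delta'$ therefore contains $1\otimes G'$. Hence the affine span of $\Delta'(\pi(0)\otimes v(0))$ has the form $U\otimes\mathbb C^d$.

Some non-zero power of the commutator of $B_0\otimes A_0$ and $B_1\otimes A_1$ lies in $\Delta'$. It acts on the first factor through a translation $x\mapsto x+x_0$ with $x_0\ne0$. So $U$ contains all the vectors $\pi(jx_0)$, $j\in\mathbb Z$, and $U=\mathbb C^{t+1}$. This proves (A).

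For $W$, take the last block of $d$ coordinates. The matrices restrict to $q^tA_i$, so (B) holds. The linear form restricts to a non-zero multiple of $\ell$. Telescoping is unaffected by these scalings, so (C) follows from Lemma 3.1 and the irrationality of $f(1/b)$. Theorem 3.2 now applies. ∎

### 8.3. Proof of Corollary 2.5

Let $P(z)=1+\alpha z+\beta z^2$ and $f(z)=\prod_{k\ge0}P(z^{2^k})$. Note that $\alpha\beta\ne0$. The column $F$ with entries $f$ and $zf$ satisfies (1.1) with $q=2$ and
$$A_0=\begin{pmatrix}1&\beta\\0&\alpha\end{pmatrix},\qquad A_1=\begin{pmatrix}\alpha&0\\1&\beta\end{pmatrix}.$$
In particular, $b$ is admissible.

*Strong irreducibility.* We have
$$\det(A_0A_1-A_1A_0)=\alpha\beta(\alpha-\beta-1)\ne0,$$
so there is no common eigenline. As $(\alpha,\beta)\ne(-1,1)$, one of $A_0$, $A_1$ has infinite order in $\mathrm{PGL}_2$. A finite stable set of lines would thus consist of two lines, exchanged by two of the matrices $A_0$, $A_1$, $A_0A_1$. Two of the traces $1+\alpha$, $\alpha+\beta$, $\alpha+\beta+\alpha\beta$ would then vanish. This forces $(\alpha,\beta)=(-1,1)$, which is excluded.

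*Inequivalence.* The quantities
$$\frac{(\operatorname{tr}A_0)^2}{\det A_0}=\alpha+2+\frac1\alpha,\qquad\frac{\det(A_0A_1-A_1A_0)}{\det A_0\det A_1}=\frac{\alpha-\beta-1}{\alpha}$$
are invariant under equivalence, and they determine the integers $\alpha$ and $\beta$.

*Irrationality.* If $f(1/b)$ were rational, then Theorem 2.1 with $\ell=(1,0)$ would show that $f$ is a rational function. Since $f(z)=P(z)f(z^2)$ and $f(0)=1$, any zero of $f$ would produce infinitely many zeros by extraction of square roots. Hence $f=1/E$ for a polynomial $E$ with $E(0)=1$ and $E(z^2)=P(z)E(z)$.

Then $E$ is quadratic and its set of roots is stable under squaring. So $E$ is $(1-z)^2$, $1-z^2$ or $1+z+z^2$. These give $(\alpha,\beta)=(2,1)$, $(0,1)$ and $(-1,1)$, all of which are excluded.

The corollary now follows from Theorem 2.3. ∎
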